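# Approximation to real numbers by algebraic integers of large degree

Claude

*Autonomous unpublished manuscript*

*2020 Mathematics Subject Classification: Primary 11J13; Secondary 11J04, 11J82.*

## 1. Introduction

In 1969, H. Davenport and W. M. Schmidt [6] proved that every transcendental real number can be approximated by algebraic integers of degree at most $n$ with an exponent of about $n/2$. For $n=3$ they obtained the exponent $\gamma^2$, where $\gamma=(1+\sqrt5)/2$, and D. Roy [11, 12] showed by means of his extremal numbers that this value is best possible. We consider here large degrees, and ask whether the factor $1/2$ can be increased.

Fix a transcendental real number $\xi$. Let $H(P)$ be the largest absolute value of the coefficients of a polynomial $P$, and let $H(\alpha)$ be the height of the minimal polynomial of $\alpha$ over $\mathbf Z$. For $\mathbf x=(x_0,\dots,x_n)\in\mathbf R^{n+1}$, put
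$$\|\mathbf x\|=\max_i|x_i|\quad\text{and}\quad L(\mathbf x)=\max_i|x_0\xi^i-x_i|.$$
We use the standard exponents (see [3]).

- $w_n$ is the supremum of the $w$ for which $|P(\xi)|\le H(P)^{-w}$ has infinitely many solutions $P\in\mathbf Z[T]$ of degree $\le n$. We put $w_0=0$.
- $\hat w_n$ is the supremum of the $w$ such that, for every large $X$, some non-zero $P\in\mathbf Z[T]$ of degree $\le n$ satisfies $H(P)\le X$ and $|P(\xi)|\le X^{-w}$.
- $\hat\lambda_n$ is the supremum of the $\lambda$ such that, for every large $X$, some non-zero $\mathbf x\in\mathbf Z^{n+1}$ satisfies $\|\mathbf x\|\le X$ and $L(\mathbf x)\le X^{-\lambda}$.

Write $\theta_n=1/\hat\lambda_n$. The box principle gives $\theta_n\le n\le\hat w_n\le w_n$. By Lemma 1 of [6], for each $\tau<\theta_n+1$ there are infinitely many algebraic integers $\alpha$ of degree at most $n+1$ with
$$|\xi-\alpha|\le H(\alpha)^{-\tau}.\tag{1.1}$$
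The two general bounds of Davenport and Schmidt, the first as refined by M. Laurent [8] for odd $n$, are
$$\hat\lambda_n\le 2/n\quad\text{and}\quad \hat w_n\le 2n-1.\tag{1.2}$$
Later work, including [1, 4, 13, 14], improved the terms of lower order. For large $n$, A. Poëls and Roy [10] proved $\theta_n\ge n/2+c\sqrt n$, and Poëls [9] proved $\hat w_n\le 2n-cn^{1/3}$, with absolute constants $c>0$.

Our first result improves the main term, except when the sequence $(w_m)$ has a very particular shape.

**Theorem 1.1.** *Let $n\ge3$. The inequality (1.1) with $\tau=0.501(n+1)$ has infinitely many solutions in algebraic integers of degree at most $n+1$, except possibly when*
$$w_{\lfloor n/3\rfloor}<n\quad\text{and}\quad w_{\lfloor 2n/3\rfloor}=w_n>5n.\tag{1.3}$$

In particular, the conclusion holds in every degree when $(w_m)$ is strictly increasing. It holds in all large degrees when $\liminf w_m/m>3$, which includes the $U$-numbers (those with $w_m=\infty$ for some $m$).

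Recall that $\xi$ is an $S$-number of type $t$ if $t=\limsup w_m/m$ is finite. For these numbers there is no exception in large degree.

**Theorem 1.2.** *If $\xi$ is an $S$-number of type $t$, then*
$$\limsup_{n\to\infty} n\hat\lambda_n\le 2-\frac{3-2\sqrt2}{t}.$$
*For every large $n$, the inequality (1.1) with $\tau=\big(\frac12+\frac1{24t}\big)(n+1)$ has infinitely many solutions in algebraic integers of degree at most $n+1$.*

Thus the factor $1/2$ can be increased in all large degrees for every transcendental real number outside Mahler's class $T$, a class of Hausdorff dimension zero (see [3]). I have not been able to treat every $T$-number. Those left open satisfy (1.3) along a sequence of degrees on which $w_n/n$ is unbounded. Nor do I determine the optimal exponent in any new degree.

The next result sharpens both main terms in (1.2), with no hypothesis on $\xi$.

**Theorem 1.3.** *For each $n\ge3$, we have*
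$$\hat\lambda_n\le\frac2n-\frac1{45\,w_n}\quad\text{and}\quad \hat w_n\le 2n-\frac{n^2}{40\,w_n}.\tag{1.4}$$
*Moreover, if $w_{n-1}<w_n$, then $\hat w_n\le1.99\,n$.*

For example, $w_n=O(n\log n)$ when $\xi=\pi$ (see [15]), and so $\theta_n\ge n/2+cn/\log n$ in that case.

The new step in the proofs is a descent to smaller degree. From a simultaneous approximation and two coprime polynomials that are small at $\xi$, we build a third small polynomial whose degree is much lower. Its simplest consequence is the following.

**Theorem 1.4.** *Let $1\le d\le n$ and $k=2d-n-2$. If $k<0$, then $\hat w_d\le\theta_n$. If $k\ge0$, then*
$$\hat w_d\le\theta_n+w_k+1.\tag{1.5}$$

The case $k<0$ is known [13]. For $n=d=2$, Roy's extremal numbers have $\hat w_2=\gamma^2$ and $\theta_2=\gamma$, so they give equality in (1.5).

Sections 2 and 3 contain the algebraic construction and the estimates attached to it. Theorem 1.4 is proved in Section 4. Section 5 recalls, with proofs, known properties of minimal points. Sections 6, 7 and 8 then treat simultaneous approximation, algebraic integers and polynomial approximation in turn.

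**Notation.** The constants implied by $\ll$, $\gg$, $\sim$ and $O$ may depend on $\xi$, on the degrees and on the exponents fixed in each argument. Here $A\sim B$ means $A\ll B\ll A$. An *irreducible* polynomial is a non-constant irreducible element of $\mathbf Z[T]$, and *coprime* means coprime in $\mathbf Q[T]$. Polynomials are identified with their vectors of coefficients, and $|\cdot|_2$ is the Euclidean norm.

## 2. A construction with Bezoutians

To $\mathbf x\in\mathbf Z^{n+1}$ we attach the linear form $\varphi=\varphi_{\mathbf x}$ on polynomials of degree $\le n$ which sends the $i$-th power of the variable to $x_i$. On polynomials in two variables $T$ and $U$, it acts on $U$. For $P,Q\in\mathbf Z[T]$ of degree $\le n$, put
$$\tilde P(T)=\varphi\Big(\frac{P(T)-P(U)}{T-U}\Big),\qquad B(T,U)=\frac{P(T)Q(U)-P(U)Q(T)}{T-U}.$$
These are the classical Padé numerator of $P$ and the Bezoutian of $P$ and $Q$. Define
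$$D=\varphi(B)=Q\tilde P-P\tilde Q\in\mathbf Z[T].\tag{2.1}$$

**Lemma 2.1.** *Suppose that $\mathbf x\neq0$, that $P$ and $Q$ are coprime, and that $e=\max\{\deg P,\deg Q\}$ satisfies $1\le e\le n$. If*
$$\varphi(U^iP(U))=\varphi(U^iQ(U))=0\qquad(0\le i\le n-e),\tag{2.2}$$
*then $D\ne0$ and $\deg D\le 2e-n-2$.*

*Proof.* We may assume that $P=p_eT^e+\dots+p_0$ with $p_e\neq0$. If $D=0$, then $P$ divides $\tilde P$, and so $\tilde P=0$ because $\deg\tilde P<e$. For $0\le j<e$, the coefficient of $T^{e-1-j}$ in $\tilde P$ is $p_ex_j+\dots+p_{e-j}x_0$. Hence $x_0=\dots=x_{e-1}=0$. The relations (2.2) for $P$ then give $\mathbf x=0$, a contradiction.

Now put $m=n-e+1$. We have
$$(T^m-U^m)B(T,U)=\sum_{i=0}^{m-1}T^{m-1-i}U^i\big(P(T)Q(U)-P(U)Q(T)\big).$$
Both sides have degree at most $n$ in $U$, and $\varphi$ annihilates the right hand side by (2.2). Thus $T^mD=\varphi(U^mB)$. This polynomial has degree at most $e-1$ in $T$, so $\deg D\le e-1-m=2e-n-2$. ∎

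## 3. Auxiliary estimates

We use three classical facts. The first two can be found in Appendix A of [3].

Gelfond's lemma states that $H(PQ)\sim H(P)H(Q)$ for polynomials of bounded degree. It implies that, for $0<w<w_d$, infinitely many irreducible $P$ of degree $\le d$ satisfy $|P(\xi)|\le H(P)^{-w}$.

If $P,Q\in\mathbf Z[T]$ are coprime and non-constant, of degrees at most $p$ and $q$, then their resultant gives
$$1\ll H(P)^{q-1}H(Q)^p|P(\xi)|+H(P)^qH(Q)^{p-1}|Q(\xi)|.\tag{3.1}$$

Finally, the integer vectors orthogonal to linearly independent integer vectors $\mathbf y_1,\dots,\mathbf y_l$ form a lattice of covolume at most $|\mathbf y_1\wedge\dots\wedge\mathbf y_l|_2$.

We also note that, for any polynomial $F$ of degree $\le n$,
$$\varphi_{\mathbf x}(F)=x_0F(\xi)+O\big(L(\mathbf x)H(F)\big).\tag{3.2}$$

The device in the first lemma goes back to Wirsing [16] and to [6].

**Lemma 3.1.** *Let $0<\omega<\hat w_d$. For each irreducible $P$ of degree $\le d$ and large height $H$, there is a non-constant $Q\in\mathbf Z[T]$ of degree $\le d$, coprime to $P$, with $H(Q)\le H$ and $|Q(\xi)|\ll H^{-\omega}$.*

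*Proof.* By Gelfond's lemma, there is a constant $0<c<1$ such that every non-zero multiple of $P$ in $\mathbf Z[T]$ of degree $\le d$ has height $>cH$. Apply the definition of $\hat w_d$ with $X=cH$. ∎

**Lemma 3.2.** *Let $1\le d\le n$. There is a constant $c>0$ with the following property. Let $P,Q\in\mathbf Z[T]$ be coprime and non-constant, of degree $\le d$ and height $\le H$, with $|P(\xi)|\le\delta$ and $|Q(\xi)|\le\delta$. Let $\mathbf x\in\mathbf Z^{n+1}$ be a non-zero point with*
$$\|\mathbf x\|\delta+L(\mathbf x)H\le c.$$
*Then there is a non-zero $D\in\mathbf Z[T]$ with*
$$\deg D\le 2d-n-2,\qquad H(D)\ll H,\qquad |D(\xi)|\ll\|\mathbf x\|H\delta.$$

*Proof.* If $c$ is small, (3.2) shows that the integers in (2.2) have absolute value less than $1$. So they vanish, and Lemma 2.1 applies to the polynomial $D$ of (2.1). Since $\tilde P$ and $\tilde Q$ have height $\ll\|\mathbf x\|H$, formula (2.1) gives the bound for $|D(\xi)|$.

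By (3.2), the polynomial $D(T)-x_0B(T,\xi)$ has height $\ll L(\mathbf x)H^2$. Moreover $B(T,\xi)$ is the quotient of $P(T)Q(\xi)-P(\xi)Q(T)$ by $T-\xi$, so its height is $\ll H\delta$. Therefore
$$H(D)\ll H\big(\|\mathbf x\|\delta+L(\mathbf x)H\big)\ll H.\qquad∎$$

**Lemma 3.3.** *Let $0<\theta<\omega$ and assume $w_n<\infty$. Let $P,S\in\mathbf Z[T]$ be non-zero with $\deg(PS)\le n$ and*
$$H(PS)\le Y,\qquad |P(\xi)S(\xi)|\le Y^{-\omega},\qquad |S(\xi)|\gg H(S)^{-\theta}.$$
*Then $|P(\xi)|\ll H(P)^{-\omega}$ and $Y^{(\omega-\theta)/w_n}\ll H(P)\ll Y$.*

*Proof.* Gelfond's lemma gives $H(P)H(S)\ll Y$. Hence
$$|P(\xi)|\ll Y^{\theta-\omega}H(P)^{-\theta}\ll H(P)^{-\omega}.$$
The lower bound for $H(P)$ follows by comparing the first of these inequalities with $|P(\xi)|\gg H(P)^{-w_n-\theta}$. ∎

## 4. Descent to smaller degree

**Proposition 4.1.** *Let $1\le d\le n$ and $\theta_n<\theta<\omega<\hat w_d$. Let $P$ be irreducible, of degree $\le d$ and large height $H$, with $|P(\xi)|\ll H^{-\omega}$. Then there is a non-zero $D\in\mathbf Z[T]$ with*
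$$\deg D\le2d-n-2,\qquad H(D)\ll H,\qquad|D(\xi)|\ll H^{-(\omega-\theta-1)}.$$

*Proof.* Take $Q$ from Lemma 3.1, so that $\delta=\max\{|P(\xi)|,|Q(\xi)|\}\ll H^{-\omega}$. Let $c$ be the constant of Lemma 3.2. Since $1/\theta<\hat\lambda_n$, there is a non-zero $\mathbf x\in\mathbf Z^{n+1}$ with $L(\mathbf x)\le c/(2H)$ and $\|\mathbf x\|\ll H^\theta$. For large $H$ we have $\|\mathbf x\|\delta\le c/2$, and Lemma 3.2 applies. ∎

*Proof of Theorem 1.4.* We may assume that $\hat w_d>\theta_n$. Choose $\theta$ and $\omega$ as in the proposition. Since $\omega<w_d$, it applies to polynomials $P$ of arbitrarily large height. The existence of $D$ forces $k\ge0$.

If $\omega-\theta-1>0$, the non-zero numbers $D(\xi)$ tend to $0$. So $k\ge1$, infinitely many distinct $D$ occur, and $w_k\ge\omega-\theta-1$. This last inequality is trivial when $\omega-\theta-1\le0$. Letting $\theta\to\theta_n$ and $\omega\to\hat w_d$ gives (1.5). ∎

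Taking $d=\lceil n/2\rceil$, we recover $\theta_n\ge n/2$.

## 5. Minimal points

The results of this section are not new. The argument of Lemma 5.1 originates in [6] and [8], and versions of it appear in [2] and [10]. Inequalities of the kind given in Proposition 5.2 are due to J. Schleischitz [13, 14].

Fix $n\ge2$ and a sequence of *minimal points* $(\mathbf x_i)_{i\ge1}$ in $\mathbf Z^{n+1}$. Thus $X_i=\|\mathbf x_i\|$ increases, $L_i=L(\mathbf x_i)$ decreases to $0$, and $L(\mathbf x)\ge L_i$ for each non-zero integer point with $\|\mathbf x\|<X_{i+1}$. For any $\theta>\theta_n$, we have
$$X_i\le L_{i-1}^{-\theta}\quad\text{for all large } i.\tag{5.1}$$

For a non-zero $\mathbf x\in\mathbf Z^{n+1}$ and $0\le j\le n$, let $I_j(\mathbf x)$ be the space of $A\in\mathbf Q[T]$ of degree $\le j$ with $\varphi_{\mathbf x}(T^mA)=0$ for $0\le m\le n-j$. It is the orthogonal complement of the vectors
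$$\mathbf y_m=(x_m,\dots,x_{m+j})\qquad(0\le m\le n-j).$$
We have $\mathbf y_m=\xi^m\mathbf y_0+O(L(\mathbf x))$. So, if these vectors are linearly independent, then
$$\operatorname{covol}\big(I_j(\mathbf x)\cap\mathbf Z[T]\big)\ll\|\mathbf x\|L(\mathbf x)^{n-j}.\tag{5.2}$$

We use Sylvester's theorem on apolarity in the following form (see Theorem 1.44 of [7]). Let $\rho\geq1$ be the least index with $I_\rho(\mathbf x)\ne0$, and suppose that $\rho\le n/2$. Then $I_\rho(\mathbf x)$ is spanned by one primitive polynomial $A\in\mathbf Z[T]$, and
$$I_j(\mathbf x)=A\cdot\mathbf Q[T]_{\le j-\rho}\qquad(\rho\le j\le n+1-\rho).$$

**Lemma 5.1.** *If $0\le r<n/2$ and $\theta_n<n-r+1$, then $I_r(\mathbf x_i)=0$ for all large $i$.*

*Proof.* Fix $\theta$ with $\theta_n<\theta<n-r+1$. Suppose that $I_r(\mathbf x_i)\neq0$ for some large $i$. Let $\rho=\rho_i\le r$ and $A=A_i$ be given by Sylvester's theorem.

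For $j=n+1-\rho$, the space $I_j(\mathbf x_i)$ has codimension $\rho$, so (5.2) applies. Its integer points have the basis $A,TA,\dots,T^{n+1-2\rho}A$. By homogeneity and compactness, the exterior product of this basis has norm $\gg H(A)^{n+2-2\rho}$. Using (5.1), we get
$$H(A)^{n+2-2\rho}\ll X_iL_i^{\rho-1}\le L_{i-1}^{-(\theta-\rho+1)}.$$
Since $\theta-\rho+1<n+2-2\rho$, the product $H(A)L_{i-1}$ is arbitrarily small when $i$ is large.

From $\varphi_{\mathbf x_i}(A)=0$ and (3.2), we obtain
$$X_i|A(\xi)|\ll H(A)L_i.\tag{5.3}$$
Hence the integers $\varphi_{\mathbf x_{i-1}}(T^mA)$ with $0\le m\le n-\rho$ are $O(H(A)L_{i-1})$, and so they vanish. Thus $A_i\in I_{\rho_i}(\mathbf x_{i-1})$. It follows that $\rho_{i-1}\le\rho_i$, and that $A_{i-1}=\pm A_i$ in case of equality.

If $I_r(\mathbf x_i)\neq0$ for infinitely many $i$, descending induction shows that this holds for all large $i$. Then $\rho_i$ is eventually constant, and so is $A_i$ up to sign. By (5.3), this polynomial vanishes at $\xi$, which is impossible. ∎

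**Proposition 5.2.** *Let $0\le r<n/2$ and $d=n-r$. If $\theta_n<d+1$, then*
$$w_r\le\theta_n\quad\text{and}\quad\hat w_d-\theta_n\ge(\theta_n+1)\frac{d-\theta_n}{\theta_n-r}.\tag{5.4}$$

*Proof.* Fix $\theta>\theta_n$. For large $Y$, let $\mathbf x$ be the first minimal point with $L(\mathbf x)\le1/Y$. By (5.1) and Lemma 5.1, we have $\|\mathbf x\|\le Y^\theta$ and $I_r(\mathbf x)=0$.

Let $A\in\mathbf Z[T]$ have degree $\le r$ and large height. One of the integers $\varphi_{\mathbf x}(T^mA)$ with $0\le m\le d$ is non-zero, so
$$1\ll Y^\theta|A(\xi)|+H(A)/Y.$$
Taking for $Y$ a large constant multiple of $H(A)$, we get $|A(\xi)|\gg H(A)^{-\theta}$. This proves the first inequality.

The condition $I_r(\mathbf x)=0$ also means that the $r+1$ vectors defining $I_d(\mathbf x)$ are linearly independent. So $\Lambda=I_d(\mathbf x)\cap\mathbf Z[T]$ has rank $d-r$, and its covolume is $\ll\|\mathbf x\|Y^{-r}$ by (5.2). On the real span of $\Lambda$, formula (3.2) gives $|P(\xi)|\ll H(P)/(Y\|\mathbf x\|)$. In that space, the convex body
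$$H(P)\le H,\qquad|P(\xi)|\le HY^{-\theta-1}$$
therefore has volume $\gg H^{d-r}\|\mathbf x\|Y^{-\theta}$. By Minkowski's theorem, it contains a non-zero point of $\Lambda$ when $H$ is a large constant multiple of $Y^{(\theta-r)/(d-r)}$. Since $\theta_n\ge n/2>r$ and $Y$ is any large number, we conclude that
$$\hat w_d+1\ge\frac{(\theta+1)(d-r)}{\theta-r}.$$
Let $\theta\to\theta_n$ and subtract $\theta_n+1$ from both sides. ∎

## 6. Simultaneous approximation

In this section we prove the first inequality of (1.4). The plan is to apply Proposition 4.1 at heights close enough to one another to bound $\hat w_k$ from below, and then to use (1.2) in degree $k$.

**Proposition 6.1.** *Let $n/2<d\le(2n+1)/3$, and put $k=2d-n-2$ and $\Delta=\hat w_d-\theta_n$. Suppose that $k\ge1$, $\theta_n<d+1$, $\Delta>1$ and $w_n<\infty$. Then*
$$\Delta(\Delta-1)\le(2k-1)\,w_n.$$

*Proof.* Put $r=n-d$, and fix $\theta>\theta_n$ and $\omega<\hat w_d$ with $\omega-\theta>1$. For large $Y$, choose a non-zero $R\in\mathbf Z[T]$ of degree $\le d$ with $H(R)\le Y$ and $|R(\xi)|\le Y^{-\omega}$.

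Since $d\le2r+1$, the polynomial $R$ has at most one irreducible factor of degree $>r$, counted with multiplicity. Write $R=PS$, where $P$ is this factor, or $P=1$ if there is none. Proposition 5.2 gives $w_r<\theta$, and so $|S(\xi)|\gg H(S)^{-\theta}$ by Gelfond's lemma. Lemma 3.3 then yields
$$|P(\xi)|\ll H(P)^{-\omega}\quad\text{and}\quad Y^{(\omega-\theta)/w_n}\ll H(P)\ll Y.$$
In particular $P\ne1$. Proposition 4.1 provides a non-zero $D\in\mathbf Z[T]$ of degree $\le k$ with
$$H(D)\ll Y\quad\text{and}\quad|D(\xi)|\ll Y^{-(\omega-\theta)(\omega-\theta-1)/w_n}.$$
This holds for every large $Y$, so $(\omega-\theta)(\omega-\theta-1)/w_n\le\hat w_k\le2k-1$. Let $\omega-\theta\to\Delta$. ∎

*Proof of the first inequality of (1.4).* Write $\theta_n=n/2+s$ with $s\ge0$. We may assume that $w_n<\infty$, and must then show that $90\,s\,w_n\ge n\theta_n$. Since $w_n\ge n\ge\theta_n$, we may also assume that $s<n/90$.

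Let $d$ be the least integer greater than $n/2+4s$. Then $d<49n/90+1\le n$, since $n\ge3$. Put $r=n-d$ and $k=2d-n-2$, so that $k\le8s$. With $u=d-n/2>4s$, Proposition 5.2 gives
$$\Delta=\hat w_d-\theta_n\ge(\theta_n+1)\frac{u-s}{u+s}>\frac35(\theta_n+1)>1.$$
By Theorem 1.4, this forces $k\ge1$. Hence $s\ge1/8$ and $n\ge12$, which implies $d\le(2n+1)/3$ and $\theta_n\ge6$. Proposition 6.1 now gives
$$16\,s\,w_n\ge\Delta(\Delta-1)\ge\frac9{25}(\theta_n+1)\Big(\theta_n-\frac23\Big)\ge\frac9{25}\theta_n^2\ge\frac9{50}n\theta_n.$$
The conclusion follows because $800/9<90$. ∎

## 7. Approximation by algebraic integers

The bound just proved is weak when $w_n/n$ is large. In that case we use the following estimate of Liouville type, an analogue for $\hat\lambda_n$ of the bounds for $\hat w_n$ in [4].

**Proposition 7.1.** *If $2\le j\le n$ and $w_{j-1}<w_n$, then*
$$\frac1{\theta_n+1}\le\frac1j+\frac2{w_n+1}.$$

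*Proof.* Fix $w$ with $w_{j-1}<w<w_n$, and fix $\theta>\theta_n$. For some $e$ with $j\le e\le n$, there are irreducible polynomials $P$ of degree $e$ and arbitrarily large height $H$ with $|P(\xi)|\le H^{-w}$. Define $Y$ by $Y^{\theta+1}=H^{w+1}$. Choose a non-zero $\mathbf x\in\mathbf Z^{n+1}$ with $\|\mathbf x\|\le Y^\theta$ and $L(\mathbf x)\le1/Y$.

As $x_0\ne0$, the polynomial $\tilde P$ of Section 2 has degree $e-1$, and so it is coprime to $P$. Its height is $\ll Y^\theta H$. By (3.2), the polynomial $E=(T-\xi)\tilde P-x_0P$ satisfies
$$H(E)\ll\|\mathbf x\|\,|P(\xi)|+L(\mathbf x)H\ll H/Y.$$
Row operations on Sylvester's matrix show that the resultant of $P$ and $\tilde P$ is, up to sign, the determinant of
$$P,\ TP,\dots,\ T^{e-2}P,\quad\tilde P,\quad E,\ TE,\dots,\ T^{e-2}E.$$
It is a non-zero integer, so
$$1\ll H^{e-1}\cdot Y^\theta H\cdot(H/Y)^{e-1}=H^{w+2e}\,Y^{-e}.$$
Letting $H\to\infty$, we get
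$$\frac1{\theta+1}\le\frac{w+2e}{e(w+1)}\le\frac1j+\frac2{w+1}.$$
It remains to let $\theta\to\theta_n$ and $w\to w_n$. ∎

*Proof of Theorem 1.1.* It suffices to show that $\theta_n+1>0.501(n+1)$ when (1.3) fails. For $n<499$ this follows from $\theta_n\ge n/2$, so assume $n\ge499$. There are three cases.

If $w_n\le5n$, then Section 6 gives $\hat\lambda_n\le449/(225n)$, and so $\theta_n>0.501\,n$.

If $w_r\ge n$ for $r=\lfloor n/3\rfloor$, then Proposition 5.2 shows that $\theta_n\ge n-r+1$ or $\theta_n\ge w_r$. Either way $\theta_n\ge2n/3$.

In the remaining case, $w_n>5n$ and $w_{\lfloor2n/3\rfloor}<w_n$. Proposition 7.1 with $j=\lfloor2n/3\rfloor+1$ gives
$$\frac1{\theta_n+1}<\frac3{2n}+\frac2{5n}=\frac{19}{10n},$$
and $10n/19>0.501(n+1)$. ∎

*Proof of Theorem 1.2.* Write $\liminf\theta_n/n=\vartheta=1/2+\sigma$, where $0\le\sigma\le1/2$. Suppose that $\sigma<\beta<1/2$. Let $n$ tend to infinity along a sequence with $\theta_n/n\to\vartheta$, and take $d=\lfloor(1/2+\beta)n\rfloor$. Then $k=2d-n-2$ satisfies $k/n\to2\beta$. For large $n$, Theorem 1.4 and Proposition 5.2 give
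$$w_k+1\ge(\theta_n+1)\frac{d-\theta_n}{\theta_n-n+d}.$$
Dividing by $n$ and passing to the limit, we find
$$2t\beta\ge\vartheta\,\frac{\beta-\sigma}{\beta+\sigma}.\tag{7.1}$$
If $\sigma=0$, this fails for small $\beta$. So $\sigma>0$.

If $(1+\sqrt2)\sigma<1/2$, we take $\beta=(1+\sqrt2)\sigma$ in (7.1) and obtain
$$2-\frac1\vartheta=\frac{2\sigma}\vartheta\ge\frac{3-2\sqrt2}t.$$
Otherwise $2\sigma\ge\sqrt2-1$, and the same inequality holds because $\vartheta\le1\le t$. This proves the first assertion. It also gives $\sigma\ge(3-2\sqrt2)/(4t)>1/(24t)$, and the second assertion follows from (1.1). ∎

## 8. Polynomial approximation

It remains to prove the statements of Theorem 1.3 about $\hat w_n$. Here no simultaneous approximation is given in advance, so we produce one from small polynomials.

**Lemma 8.1.** *Let $F_1,\dots,F_l\in\mathbf Z[T]$ be linearly independent, of degree $\le N$ and height $\le Z$, with $|F_i(\xi)|\le\delta$ for each $i$. Suppose that $k=N-l\ge1$. If $Y$ is large and $\delta Z^{l-1}\le Y^{-k-1}$, then there is a non-zero $\mathbf x\in\mathbf Z^{N+1}$ with*
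$$\|\mathbf x\|\ll Y^kZ^l\quad\text{and}\quad L(\mathbf x)\ll1/Y.$$

*Proof.* Let $V\subset\mathbf R^{N+1}$ be the orthogonal complement of the $F_i$. It has dimension $k+1$. Put $M=|F_1\wedge\dots\wedge F_l|_2$, so that $1\le M\ll Z^l$ and $V\cap\mathbf Z^{N+1}$ has covolume at most $M$.

Write $\Xi=(1,\xi,\dots,\xi^N)=\mathbf v+\mathbf u$ with $\mathbf v\in V$ and $\mathbf u\in V^\perp$. Contracting $F_1\wedge\dots\wedge F_l$ with $\Xi$ gives
$$M|\mathbf u|_2=\Big|\sum_{i=1}^l(-1)^iF_i(\xi)\bigwedge_{j\ne i}F_j\Big|_2\ll\delta Z^{l-1}\le Y^{-k-1}.$$
In particular $|\mathbf v|_2\sim1$. By Minkowski's theorem, $V$ contains a non-zero integer point $\mathbf x=a\mathbf v+\mathbf z$ with $|a|\ll MY^k$, $\mathbf z\perp\mathbf v$ and $|\mathbf z|_2\le1/Y$. Its norm is $\ll Y^kZ^l$. Since $\mathbf x=a\Xi-a\mathbf u+\mathbf z$ and $L(\Xi)=0$, we also have $L(\mathbf x)\ll1/Y$. ∎

*Proof of the second inequality of (1.4).* Put $\mu=2n-\hat w_n$, so that $\mu\ge1$ by (1.2). We may assume that $w_n<\infty$ and, since $w_n\ge n$, that $\mu<n/40$. Put
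$$m=\lfloor\mu\rfloor,\qquad k=3m,\qquad N=2n-2-k,$$
and fix $\omega$ with $2n-m-1<\omega<\hat w_n$. Then $1\le m<n/40$ and $N\ge n$.

*Step 1: factorization.* Let $A$ be irreducible of degree $j\le n-m$. Since $n+j-1<\omega$, Lemma 3.1 and (3.1) give
$$|A(\xi)|\gg H(A)^{-(n+j-1)}.\tag{8.1}$$
For large $Y$, choose a non-zero $R\in\mathbf Z[T]$ of degree $\le n$ with $H(R)\le Y$ and $|R(\xi)|\le Y^{-\omega}$. By (8.1) and Gelfond's lemma, $R$ has an irreducible factor $P$ of degree $>n-m$. Write $R=PS$. Then $\deg S<m$, and (8.1) gives $|S(\xi)|\gg H(S)^{-(n+m)}$. Since $\omega-(n+m)>n-3m>37n/40$, Lemma 3.3 yields
$$|P(\xi)|\ll H^{-\omega}\quad\text{and}\quad Y^{37n/(40w_n)}\ll H\ll Y,\qquad\text{where } H=H(P).\tag{8.2}$$

*Step 2: descent.* We claim that there is a non-zero $D\in\mathbf Z[T]$ with
$$\deg D\le k,\qquad H(D)\ll H,\qquad|D(\xi)|\ll H^{-n/6}.\tag{8.3}$$
Apply Step 1 again with $H^{9/10}$ in place of $Y$. This gives a product $P_0S_0$ with $|P_0(\xi)S_0(\xi)|\le H^{-9\omega/10}$. Here $P_0$ is irreducible of degree $>n-m$ and height $H_0\ll H^{9/10}$, it satisfies $|P_0(\xi)|\ll H_0^{-\omega}$, and $\deg S_0<m$.

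Suppose first that $H_0<H^{3/5}$. Then $P_0$ and $P$ are coprime, and (3.1) gives
$$1\ll H_0^{n-1}H^n|P_0(\xi)|+H_0^nH^{n-1-\omega}.$$
The last term tends to $0$ because $\omega>8n/5$. Hence $|P_0(\xi)|\gg H^{-(8n-3)/5}$, and so $|S_0(\xi)|\ll H^{-\nu}$ with
$$\nu=\frac{9\omega}{10}-\frac{8n-3}5>\frac n5-\frac{9m+3}{10}\ge\frac{n-6m}5>\frac n6.$$
Thus $D=S_0$ satisfies (8.3).

Suppose now that $H_0\ge H^{3/5}$. Let $Q$ and $Q_0$ be attached to $P$ and $P_0$ by Lemma 3.1. Consider the $l=2(n-1-k)=N-k$ polynomials
$$T^iP_0,\quad T^iQ_0\qquad(0\le i\le n-2-k).$$
They have degree $\le N$ and height $\le H_0$. They are linearly independent, because $P_0$ and $Q_0$ are coprime and $\deg P_0>n-2-k$. Their absolute values at $\xi$ are at most some $\delta\ll H_0^{-\omega}$, and
$$l-1-\omega<m-2(k+1)<-\tfrac53(k+1).$$
Therefore $\delta H_0^{l-1}H^{k+1}\to0$. We may thus apply Lemma 8.1, with its parameter $Y$ equal to a large constant multiple of $H$. Let $c$ be the constant of Lemma 3.2 with $(d,n)$ replaced by $(n,N)$. We obtain a non-zero $\mathbf x\in\mathbf Z^{N+1}$ with $L(\mathbf x)H\le c/2$ and
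$$\|\mathbf x\|\ll H^kH_0^{2(n-1-k)}\ll H^{(9n-9-12m)/5}.$$
Since
$$\omega-1-\frac{9n-9-12m}5>\frac{n+7m-1}5>\frac n6,$$
we have $\|\mathbf x\|H^{1-\omega}\ll H^{-n/6}$. So Lemma 3.2 applies to $P$, $Q$ and $\mathbf x$. It gives a polynomial $D$ of degree at most $2n-N-2=k$ which satisfies (8.3). This proves the claim.

*Step 3: conclusion.* The estimates (8.2) and (8.3) hold for every large $Y$. Together with (1.2), they give
$$6m>2k-1\ge\hat w_k\ge\frac n6\cdot\frac{37n}{40w_n}.$$
Hence $\mu\ge m>n^2/(40w_n)$. ∎

*Proof of the last assertion of Theorem 1.3.* We use an argument of Y. Bugeaud and Schleischitz [4]. Assume that $w_{n-1}<w_n$ and $\hat w_n>1.99n$. Put $\omega=1.99n$, and fix $w$ with $\max\{\omega,w_{n-1}\}<w<w_n$. There are irreducible polynomials $P$ of degree exactly $n$ and arbitrarily large height $H$ with $|P(\xi)|\le H^{-w}$.

Define $Y$ by $Y^{-\omega}=|P(\xi)|/2$, so that $Y\ge H^{w/\omega}\ge H$. Choose a non-zero $Q\in\mathbf Z[T]$ of degree $\le n$ with $H(Q)\le Y$ and $|Q(\xi)|\le Y^{-\omega}$. It is not an integer multiple of $P$, so it is coprime to $P$. Then (3.1) gives $1\ll H^{n-1}Y^{n-\omega}$, whence $(\omega-n)w\le(n-1)\omega$.

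Letting $w\to w_n$, we find $w_n<2.02\,n$. Now (1.4) gives $\hat w_n\le2n-n/81<1.99\,n$, a contradiction. ∎
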